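\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Weyl remainder for the planar disk]{A remainder exponent below $0.62$ in the Weyl formula for the planar disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo, Wang and Wang bounded the remainder in the two-term Weyl formula for the planar disk by $O(\mu^{2/3-1/495})$, and the exponent has since been lowered to $0.62896\ldots$. By using a weighted form of decoupling inside the Bombieri--Iwaniec method, we prove the bound $O(\mu^{0.6196})$ for both the Dirichlet and the Neumann condition. The same argument gives $O(X^{0.3098})$ in the Gauss circle problem, where the best previous exponent was $0.3117\ldots$.
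\end{abstract}

\subjclass[2020]{Primary 35P20, 11P21; Secondary 11L07}
\keywords{Laplace eigenvalue, Weyl law, lattice points, exponential sum, decoupling.}
\maketitle

\section{Introduction}

For a bounded planar domain $\mathscr D$ with piecewise smooth boundary, let $\mathcal N_{\mathscr D}(\mu)$ count the Laplace eigenvalues below $\mu^2$, and write
\[
\mathcal N_{\mathscr D}(\mu)=\frac{\mathrm{Area}(\mathscr D)}{4\pi}\mu^2\mp\frac{\mathrm{Length}(\partial\mathscr D)}{4\pi}\mu+\mathcal R_{\mathscr D}(\mu),
\]
with the upper sign for the Dirichlet condition and the lower sign for the Neumann condition. Weyl's conjecture $\mathcal R_{\mathscr D}(\mu)=o(\mu)$ was proved by Ivrii \cite{Iv} and Melrose \cite{Me} under a non-periodicity assumption on the billiard flow. Lazutkin and Terman \cite{LT} showed that no fixed power saving holds for all convex domains. Power savings must therefore be sought one domain at a time.

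For the square this is the Gauss circle problem. In terms of the radius, the exponent $2/3$ was lowered to $7/11$ by Iwaniec and Mozzochi \cite{IM}, to $131/208$ by Huxley \cite{Hu03}, and to $0.62896\ldots$ by Li and Yang \cite{LY}. Recently Cen, Gao, Zhang and Zhang \cite{CGZZ} reached $209/335=0.62388\ldots$, and X.~Wang \cite{Wa} reached $293/470=0.62340\ldots$.

For the disk, Kuznetsov and Fedosov \cite{KF} and Colin de Verdi\`ere \cite{CdV} obtained the exponent $2/3$ by comparing zeros of Bessel functions with lattice points under the graph of
\begin{equation}\label{g}
g(t)=\bigl(\sqrt{1-t^2}-t\arccos t\bigr)/\pi .
\end{equation}
Guo, Wang and Wang \cite{GWW} improved this to $2/3-1/495$. Huxley's exponent was then carried over to the disk by Guo, M\"uller, Wang and Wang \cite{GMWW}, and the exponent of Li and Yang by Guo, Jiang, Wang and Yang \cite{GJWY}. The latter is the best result for the disk that we know of. We go below all the exponents just listed. Throughout the paper
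\[
\kappa=\frac{9781}{15786}=0.619599\ldots .
\]

\begin{theorem}\label{main}
For the unit disk, with the Dirichlet or the Neumann condition, and for every $\varepsilon>0$,
\[
\mathcal R_{disk}(\mu)=O_\varepsilon(\mu^{\kappa+\varepsilon}).
\]
In particular $\mathcal R_{disk}(\mu)=O(\mu^{0.6196})$.
\end{theorem}

In the other direction, Eswarathasan, Polterovich and Toth \cite{EPT} showed that the average of $|\mathcal R_{disk}|$ over $[\mu,2\mu]$ is at least a constant times $\mu^{1/2}$.

Theorem \ref{main} comes from a lattice point estimate for arbitrary smooth curves with nonzero curvature. Put $\psi(y)=y-\lfloor y\rfloor-1/2$.

\begin{theorem}\label{lattice}
Let $J_0$ be an interval of length $M\ge1$, and let $f$ be a smooth real function on the concentric interval $3J_0$ with
\[
|f''|\ge c_0M^{-1},\qquad |f^{(j)}|\le C_jM^{1-j}\quad(j\ge2),
\]
where $c_0>0$. Then for every interval $J\subset J_0$,
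\[
\sum_{n\in J\cap\Z}\psi(f(n))=O(M^{\kappa+\varepsilon}).
\]
The implicit constant depends only on $\varepsilon$, $c_0$ and the $C_j$.
\end{theorem}

\begin{corollary}\label{gauss}
We have $\#\{n\in\Z^2:|n|^2\le X\}=\pi X+O(X^{0.3098})$.
\end{corollary}

Let us describe the strategy. Poisson summation leads to two-dimensional exponential sums over frequencies of size $H$. We cut such a sum into short sums, view these as values of one model sum on a parameter space, and apply the double large sieve of Bombieri and Iwaniec \cite{BI}, in a H\"older form as in \cite{BW}. Two ingredients give the improvement.

First, for large $H$ a short arc of the curve is close to a parabola, and parabolas depend on four parameters. We decouple in all four. The relevant curve is then the twisted cubic, and a twelfth moment becomes available, where \cite{CGZZ} has fourth and sixth powers. The second spacing problem is needed only in the elementary form of \cite{IM,Hu96}.

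Second, our decoupling inequality carries square functions of shorter sums as weights. After the large sieve, these weights are evaluated on the actual curve, where they can be estimated separately. This also helps for small $H$. There we follow Heath-Brown's version \cite{HB} of Vinogradov's method, which was applied to the circle problem in \cite{CGZZ}. That one gains from the smallness of the fifth Taylor coefficient was observed in \cite{Wa}, using \cite{JO}.

The weighted inequality is a variant of refined decoupling \cite{GIOW}; see \cite{CLPY,GOS} for the moment curve and its cone. Cones and variable coefficients are handled by the iteration of \cite{PS,BHS}. We derive the form we need from the theorem of Bourgain, Demeter and Guth \cite{BDG}.

\begin{remark}
The expected exponent in Theorems \ref{main} and \ref{lattice} is $1/2$, and we fall well short of it. Even if all the pair counts in Section \ref{low} were of diagonal size, our two estimates would only meet at $13/21=0.61904\ldots$.
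\end{remark}

{\it Notations:} We write $e(x)=e^{2\pi ix}$ and $p_j=j(j+1)$. The symbols $\lesssim$, $\asymp$ and $O$ have their usual meaning, and $A\lessapprox B$ means $A\lesssim_\varepsilon H^\varepsilon B$ for every $\varepsilon>0$. An interval $\tau$ has length $|\tau|$ and center $v_\tau$, and $K\tau$ is the concentric interval of length $K|\tau|$. Dyadic intervals are those of the form $2^i[n,n+1)$.

Section \ref{dec} contains the weighted decoupling inequality and the large sieve. Sections \ref{low} and \ref{high} treat small and large frequencies. Theorem \ref{lattice} is proved in Section \ref{lat} and Theorem \ref{main} in Section \ref{spec}.

\section{Weighted Decoupling Results}\label{dec}

We use the following theorem of \cite{BDG}; see also \cite{GLYZ}.

\begin{theorem}\label{BDG}
Let $k\ge2$ and $B\ge2$. Let $\{J\}$ be boundedly overlapping subintervals of $[-2,2]$ of length $\asymp1/B$. If $h_J\in L^{p_k}(\R^k)$ has Fourier support in the $O(B^{-k})$-neighborhood of $\{(w,\dots,w^k):w\in J\}$, then
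\[
\Bigl\|\sum_J h_J\Bigr\|_{p_k}^2\lesssim_\varepsilon B^\varepsilon\sum_J\|h_J\|_{p_k}^2 .
\]
Moreover, if $|z_v|\le1$ and $v$ runs over the integers in an interval of length $\ell\ge1$, then
\[
\int_{[0,1]^k}\Bigl|\sum_v z_ve(y_1v+\dots+y_kv^k)\Bigr|^{p_k}dy\lesssim_\varepsilon\ell^{p_k/2+\varepsilon}.
\]
\end{theorem}

Let $H$ be large. We consider two models. Each has integers $b<d\le7$, powers of two $\ell_b\le\dots\le\ell_d$, a family of phases $\Phi_y(v)$, and a set $\mathcal X$ of $H^{O(1)}$ points $(r,v)$ with $r\asymp1$ and $|v|\lesssim\ell_d$. The points carry coefficients $\mathfrak a(r,v)$ with $|\mathfrak a|\le1$.

\smallskip
(P) Here $2\le b\le t\le b+1$, $\mathcal X\subset\{1\}\times\Z$, and
\[
\Phi_y(v)=y_0+y_1v+\dots+y_dv^d .
\]
We put $\lambda_j=H^{t-j}$, and $\ell_j$ is the largest power of two not exceeding $H^{1-t/(j+1)}$. Thus $\lambda_{j+1}\ell_j^{j+1}\asymp1$. The variables $(y_0,\dots,y_b)$ are taken modulo $\Z^{b+1}$, and $y_j\in Y_j=[-C\lambda_j,C\lambda_j]$ for $j>b$.

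\smallskip
(Q) Here $b=1$, $d\in\{2,3\}$, $\mathcal X\subset\{(r,u/r):(r,u)\in\Lambda\}$ for a lattice $\Lambda$, and
\[
\Phi_y(v)=y_0+y_1v+\frac{y_2v^2}{1+y_3v}.
\]
The variables $(y_0,y_1)$ are taken modulo the dual lattice $\Lambda^*$. Further $y_2\in Y_2=\pm[T_0/C,CT_0]$ with $1\le T_0\le H^{O(1)}$, and $y_3\in Y_3=[-c,c]$. The constant $c$ is so small that $|y_3v|\le1/4$ for all $v$ that occur. We assume $\ell_d=2$ and $T_0\ell_j^{j+1}\gtrsim1$ for $j<d$.

\smallskip
Let $Y$ be the resulting parameter space. By $Y^+$ we mean $Y$ with each $Y_j$ extended by $o(|Y_j|)$ as $H\to\infty$.

Fix $N=100$. For an interval $\tau$ and $D\ge1$, let $\mathcal B_D(\tau)$ consist of the smooth functions $m(r,v)$, defined for $r$ in a fixed neighborhood of the range of $r$ in $\mathcal X$, which vanish for $v\notin3\tau$ and satisfy
\[
|\partial_r^i\partial_v^jm|\le D^{i+j}|\tau|^{-j}\qquad(i+j\le N).
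\]
Define
\[
F^D_\tau(y)=1+\sup_{m\in\mathcal B_D(\tau)}\Bigl|\sum_{(r,v)\in\mathcal X}\mathfrak a(r,v)m(r,v)e(r\Phi_y(v))\Bigr|
\]
and $F_\tau=F_\tau^1$. Clearly $F_\tau\le F_\tau^D\le D^NF_\tau$.

\begin{lemma}\label{basic}
{\rm(i)} If $L\ge1$ and $|(\Phi_y-\Phi_{y'})^{(j)}|\lesssim LD|\tau|^{-j}$ on $3\tau$ for $0\le j\le N$, then $F_\tau^D(y)\lesssim L^NF_\tau^D(y')$.

{\rm(ii)} Let $\chi(v)$ equal $1$ on $3\tau$ and vanish outside $7\tau$, and put $h(y)=\sum\mathfrak a\chi e(r\Phi_y)$. Then
\[
F_\tau(y)\lesssim1+\sum_{n\in\Z^2}(1+|n|)^{-N}|h(y+n_\tau)|.
\]
Here $n_\tau$ is the translation of $(y_0,y_1)$ that adds $C^{-1}(n_0+n_1(v-v_\tau)/|\tau|)$ to the phase, for a large constant $C$.
\end{lemma}

\begin{proof}
For (i), absorb $e(r(\Phi_y-\Phi_{y'}))$ into $m$. For (ii), cut $m$ off smoothly in $r$ and regard it as a function of $(r,r(v-v_\tau)/|\tau|)$. It has bounded $C^N$ norm and bounded support. Expand it in a Fourier series on a large square.
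\end{proof}

Call a dyadic interval of length $\ell_j$, within distance $O(\ell_d)$ of the origin, an interval of \emph{level} $j$. For $\tau$ of level $k$ and $b\le j<k$ set
\[
G_{j,\tau}=\sum_{\substack{\omega\subset5^{k-j}\tau\\ \omega\text{ of level }j}}F_\omega^2,\qquad W_\tau=\prod_{j=b}^{k-1}G_{j,\tau}^{\,j+1}.
\]
We write $W_\tau^D$ for the same expression formed with the $F_\omega^D$.

\begin{proposition}\label{chain}
In both models, if $b\le k\le d$ and $\tau$ has level $k$, then
\[
\int_Y\frac{F_\tau^{p_k}}{W_\tau}\lessapprox\Bigl(\frac{\ell_k}{\ell_b}\Bigr)^{p_b/2-1}\sum_{\substack{\omega\subset5^{k-b}\tau\\ \omega\text{ of level }b}}\int_{Y^+}F_\omega^{p_b}.
\]
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=b$ being trivial. Let $p=p_k$. Fix a small $\eta>0$, a power of two $B\asymp H^\eta$, and $D=B^{2k}$. Implicit constants may depend on $\eta$, but exponents written as $O(1)$ do not. The letter $\theta$ denotes an interval of level $k-1$ in $5\tau$.

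STEP 1. \emph{The weights.} Define $A_\theta$ by
\[
A_\theta^{p/2-1}=(F_\theta^D)^{2k}\,W_\theta^D\,(\ell_{k-1}/\ell_b)^{p_b/2-1},
\]
and let $A=\sum_\theta A_\theta$. Since
\[
k+\sum_{j=b}^{k-2}(j+1)+\Bigl(\frac{p_b}2-1\Bigr)=\frac p2-1,
\]
H\"older's inequality gives $A^{p/2-1}\lesssim D^{O(1)}W_\tau(\ell_k/\ell_b)^{p_b/2-1}$. Also $p-2k=p_{k-1}$. So the proposition follows from the inductive hypothesis once we prove
\begin{equation}\label{one}
\int_YF_\tau^pA^{1-p/2}\lesssim D^{O(1)}\sum_\theta\int_{Y^+}(F_\theta^D)^pA_\theta^{1-p/2}.
\end{equation}

STEP 2. \emph{Removing the supremum.} Take a smooth partition of unity $\{\chi_\theta\}$ with $\chi_\theta$ supported in $3\theta$ and $\sum\chi_\theta=1$ on $3\tau$. Put $h_\theta=\sum\mathfrak a\chi_\theta e(r\Phi_y)$ and $h=\sum h_\theta$. By Lemma \ref{basic}(i), $A(y+n_\tau)\lesssim(1+|n|)^{2N}A(y)$. Lemma \ref{basic}(ii) and translation invariance therefore give
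\[
\|F_\tau A^{1/p-1/2}\|_p\lesssim\|A^{1/p-1/2}\|_p+\sum_{n\in\Z^2}(1+|n|)^{-2N/p}\|hA^{1/p-1/2}\|_p .
\]
The series converges because $p\le56<N$. The first term is acceptable because $F_\theta^D\ge1$. So we may replace $F_\tau$ by $|h|$ in \eqref{one}. By a smooth partition of unity in $r$, which costs $D^{O(1)}$, we may also assume that $|r-r_0|\le1/D$ for a fixed $r_0$ in all terms. We still have $|h_\theta|\lesssim F_\theta^D$.

STEP 3. \emph{The iteration.} For a union $\rho$ of intervals $\theta$, let
\[
h_\rho=\sum_{\theta\subset\rho}h_\theta,\qquad A_\rho=\sum_{\theta\subset\rho}A_\theta,\qquad\mathcal I(\rho)=\int|h_\rho|^pA_\rho^{1-p/2}\,dy.
\]
If $\rho$ is cut into $L$ pieces $\rho'$, then trivially $\mathcal I(\rho)\le L^p\sum\mathcal I(\rho')$. We use this to pass from $5\tau$ to length $\ell_k/D$, and from lengths below $D^2\ell_{k-1}$ to $\ell_{k-1}$. Now let $\rho$ be dyadic with $D^2\ell_{k-1}\le|\rho|\le\ell_k/D$, and cut it into $B$ equal pieces $\rho'$. We claim that
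\begin{equation}\label{step}
\mathcal I(\rho)\lesssim B^\eta\sum_{\rho'}\mathcal I(\rho')+\text{negligible},
\end{equation}
where the intervals $Y_j$ on the right are extended by $O(|Y_j|/D)$, and ``negligible'' means smaller than any power of $1/H$, relative to the measure of the domain. Applying \eqref{step} $O(1/\eta)$ times yields \eqref{one}.

STEP 4. \emph{Proof of \eqref{step}.} Fix the variables $y_j$ with $j>k$, and take the Taylor expansion
\[
\Phi_y(v_\rho+|\rho|w)=c_0+c_1w+\dots+c_kw^k+E_c(w).
\]
We use $c=(c_0,\dots,c_k)$ as coordinates. We check that the Jacobian is comparable to a constant, and that on a cube of side $O(D)$ which meets $Y$ the following hold:
\begin{enumerate}
\item[(a)] each $y_j$ with $j>b$ varies by $O(|Y_j|/D)$;
\item[(b)] $|\partial_c^\alpha\partial_w^jE_c(w)|\lesssim_{\alpha,j}D^{-|\alpha|}$ for $\alpha\ne0$ and $w=O(1)$.
\end{enumerate}

In model (P) the change of variables is affine and $E_c$ does not depend on $c$. The variation of $y_j$ is $\lesssim D|\rho|^{-k}H^{k-j}\lesssim\lambda_kH^{k-j}/D=\lambda_j/D$.

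In model (Q) we have
\[
\Phi_y(v_\rho+|\rho|w)=c_0+c_1w+\frac{c_2w^2}{1+\varrho w},\quad c_2=\frac{y_2|\rho|^2}{(1+y_3v_\rho)^3},\quad\varrho=\frac{y_3|\rho|}{1+y_3v_\rho},
\]
and $c_3=-c_2\varrho$. The assertion about the Jacobian follows. So does (a), because $T_0|\rho|^k\gtrsim D^4$. We have $\varrho=O(1/D)$ and $|c_2|\gtrsim D^4$. For $k=2$ the number $\varrho$ is fixed and $E_c=-c_2\varrho w^3/(1+\varrho w)$. For $k=3$ we have $E_c=c_3^2w^4/(c_2-c_3w)$, whose first derivatives in $c$ are $O(|\varrho|)$ and whose higher ones are $O(|c_2|^{1-|\alpha|})$. This gives (b) in both cases.

By (b) and Lemma \ref{basic}(i), each $A_{\rho'}$ is comparable to a constant $\bar A_{\rho'}$ on such a cube. Let $\zeta(c)=\zeta_0((c-c^*)/D)$, where $\zeta_0\ge0$ is a fixed bump function and $c^*$ is the center of the cube. By (b) and $|r-r_0|\le1/D$, each term of $\zeta h_{\rho'}$ is the product of $e(r_0\sum_jc_jw^j)$ and an amplitude whose derivatives in $c$ are $O(D^{-|\alpha|})$. Up to a negligible error, its Fourier transform is therefore supported within $D^{-1/2}=B^{-k}$ of $r_0(1,w,\dots,w^k)$. We apply Theorem \ref{BDG} for each fixed $c_0$, followed by Minkowski's and H\"older's inequalities. Up to negligible errors,
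\[
\|\zeta h_\rho\|_p^p\lesssim B^\eta\Bigl(\sum_{\rho'}\|\zeta h_{\rho'}\|_p^2\Bigr)^{p/2}\le B^\eta\Bigl(\sum_{\rho'}\bar A_{\rho'}\Bigr)^{p/2-1}\sum_{\rho'}\bar A_{\rho'}^{1-p/2}\|\zeta h_{\rho'}\|_p^p .
\]
Divide by $(\sum\bar A_{\rho'})^{p/2-1}$ and integrate over $c^*$ modulo the periods, which act on $c$ by translations. In view of (a), this proves \eqref{step}.
\end{proof}

By Lemma \ref{basic}(ii) and Theorem \ref{BDG}, the mean of $F_\omega^{p_b}$ is $\lessapprox\ell_b^{p_b/2}$ in model (P). In model (Q), orthogonality shows that the mean of $F_\omega^2$ is $\lesssim1+\#\{(r,v)\in\mathcal X:v\in3\omega\}$. Hence, for $\tau=[0,\ell_d)$,
\begin{equation}\label{Z}
\int_Y\frac{F_\tau^{p_d}}{W_\tau}\lessapprox|Y|Z,\qquad Z=\begin{cases}\ell_d^{p_b/2}&\text{in (P)},\\ \#\mathcal X+\ell_1^{-1}&\text{in (Q)}.\end{cases}
\end{equation}

The \emph{cell} of a point $y^*$ is the box $|y_j-y_j^*|\le\ell_d^{-j}$ $(0\le j\le d)$ in model (P). In model (Q) it is the box $|y_j-y_j^*|\le1$ $(j\le2)$, $|y_3-y_3^*|\le1/T_0$; here we assume that the nonzero vectors of $\Lambda^*$ have length $\gtrsim1$. Let $V$ be $|Y|$ divided by the volume of a cell.

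\begin{proposition}\label{sieve}
Let $\tau=[0,\ell_d)$, and let $y^1,\dots,y^L$ be points whose cells lie in $Y$. Let $P$ be the number of ordered pairs of indices whose cells meet modulo the periods. If $\nu>0$ and $\gamma:=1-\nu(4+p_d-p_b)/(2p_d)\ge0$, then
\[
\sum_iF_\tau(y^i)^\nu\lessapprox L^\gamma\biggl(VZP\prod_{j=b}^{d-1}\Bigl(\sum_iG_{j,\tau}(y^i)\Bigr)^{j+1}\biggr)^{\nu/p_d}.
\]
\end{proposition}

\begin{proof}
Let $\Psi$ be the sum of the periodized indicator functions of the cells, each normalized to have integral $1$. Then $\int\Psi=L$ and $\int\Psi^2\lesssim PV/|Y|$. By Lemma \ref{basic}(i), $F_\tau$ and the $G_{j,\tau}$ vary by bounded factors on each cell. With $p=p_d$ we have
\[
F_\tau^\nu\Psi=\Bigl(\frac{F_\tau^p}{W_\tau}\Bigr)^{\nu/p}(\Psi^2)^{\nu/p}\,\Psi^\gamma\prod_{j=b}^{d-1}(G_{j,\tau}\Psi)^{(j+1)\nu/p},
\]
and the exponents on the right add up to $1$. Now integrate, and use H\"older's inequality and \eqref{Z}.
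\end{proof}

\section{Estimate of Exponential Sums: Small Frequencies}\label{low}

Let $i\ge1$ be an integer and $R\subset(0,\infty)^2$ a compact rectangle. In this section we consider phases
\begin{equation}\label{mono}
\varphi(a,q)=T_1u(a/H,q/H)+\text{(an affine function)},\qquad|T_1|\asymp H^t.
\end{equation}
Here $u(x,z)$ is sufficiently close to $x^2z^{-i}$ in $C^n$ on a fixed neighborhood of $R$, for a large absolute constant $n$. We call $\delta$ \emph{admissible for $t$} if, for all such $i$, $R$ and $\varphi$,
\[
\sum_a\max_J\Bigl|\sum_{q\in J}e(\varphi(a,q))\Bigr|\lessapprox H^{2-\delta},
\]
where $J$ runs over the intervals with $\{a\}\times J\subset HR$. All estimates will be uniform in $t$.

\begin{proposition}\label{lowprop}
For $9/2\le t\le5$ the number
\[
\delta(t)=\frac1{56}\Bigl(\frac{218}{15}-\frac{12t}5+\min\Bigl(\frac23,\frac t7\Bigr)\Bigr)
\]
is admissible. For $5\le t\le6$ the number $1/42$ is admissible.
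\end{proposition}

Let $b\le t\le b+1$, and let $\lambda_j$ and $\ell_j$ be as in model (P). For $\xi=(a,q)\in\Z^2$ put
\[
F(\xi,\ell)=1+\sup_{m\in\mathcal B_1([0,\ell))}\Bigl|\sum_{v\in\Z}m(1,v)e(\varphi(a,q+v))\Bigr|.
\]
We call $\delta_j$ a \emph{saving at level $j$} if, for all $i$, $R$ and $\varphi$,
\[
\sum_{\xi\in HR}F(\xi,\ell_j)^2\lessapprox H^{2-2\delta_j}\ell_j^2 .
\]
Trivially $0$ is a saving at every level.

\begin{lemma}\label{rules}
{\rm(i)} A saving $\delta_d\le t/(d+1)$ at level $d$ is admissible.

{\rm(ii)} If $\delta'$ is admissible for every $t'\in[t-1,bt/(b+1)]$, then $\frac12\min(\delta',1-t/(b+1))$ is a saving at level $b$.

{\rm(iii)} If $\delta_b,\dots,\delta_{d-1}$ are savings at their levels, then so is the number $\delta_d$ defined by
\[
p_d\delta_d=n_d+2\sum_{j=b}^{d-1}(j+1)\delta_j,\qquad n_d=\min\Bigl(2,\frac{3t}{d+1}\Bigr)-\max(0,t-d+1).
\]
If $b=4$ and $d=7$, we may take $n_7=2$ instead.
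\end{lemma}

\begin{proof}
(i) Average the sum over the shifts $q\mapsto q+v$, with a smooth weight at scale $\ell_d$, and apply the Cauchy--Schwarz inequality. The endpoints contribute $O(H\ell_d)$.

(ii) We use Lemma \ref{basic}(ii), whose proof applies to any phase, and expand the square. This gives
\[
\sum_{\xi\in HR}F(\xi,\ell_b)^2\lesssim H^2\ell_b+\sum_{\substack{v\ne v'\\|v|,|v'|\lesssim\ell_b}}\Bigl|\sum_{\xi\in HR}e\bigl(\varphi(a,q+v)-\varphi(a,q+v')\bigr)\Bigr|.
\]
The differenced phase is of the form \eqref{mono}, with $i+1$ in place of $i$ and $-iT_1(v-v')/H$ in place of $T_1$. The latter has size $H^{t'}$ for some $t'$ in the stated range.

(iii) We use model (P), with all integers $|v|\lesssim\ell_d$ and $\mathfrak a=1$. Let $y_j(\xi)=\partial_q^j\varphi(\xi)/j!$. For $|v|\lesssim\ell_d$, the $j$th derivative of $\varphi(a,q+v)-\Phi_{y(\xi)}(v)$ is $O(\ell_d^{-j})$. Hence $F_\omega(y(\xi))\asymp F(\xi+(0,v),\ell_j)$ when $\omega=[v,v+\ell_j)$. Using the savings on a slightly larger rectangle, we get
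\[
\sum_{\xi\in HR}G_{j,\tau}(y(\xi))\lessapprox H^{2-2\delta_j}\ell_d\ell_j .
\]
Also $V\asymp\ell_d^{p_d/2}\prod_{j=b}^{d-1}\ell_j^{-(j+1)}$. We apply Proposition \ref{sieve} with $\nu=2$, which is allowed since $p_b\ge4$. It gives the assertion, provided that $P\lesssim H^{4-n_d}$.

To count the pairs, put $u_j=\partial_z^ju$ and $\ell=\ell_d$. For $j\ge1$, the map $(u_j,u_{j+1})$ is bi-Lipschitz on $R$ and the Hessian of $u_j$ is nonsingular. Indeed, these properties are stable under small perturbations, and they hold for $x^2z^{-i}$, because the Hessian determinant of $x^2z^{-k}$ is $2k(1-k)x^2z^{-2k-2}$.

Let $P_0$ count the pairs $\xi,\xi'$ with $|y_j(\xi)-y_j(\xi')|\lesssim\ell^{-j}$ for $j=d-1,d$. These conditions say that
\[
|u_d(\xi/H)-u_d(\xi'/H)|\lesssim\ell/H,\qquad|u_{d-1}(\xi/H)-u_{d-1}(\xi'/H)|\lesssim(\ell/H)^2 .
\]
So $w=\xi'-\xi$ satisfies $|w|\lesssim\ell$. For fixed $w\ne0$, the function $u_{d-1}((\xi+w)/H)-u_{d-1}(\xi/H)$ of $\xi$ has gradient $\asymp|w|/H^2$ and second derivatives $O(|w|/H^3)$. Thus $HR$ splits into $O(1)$ rectangles, on each of which one partial derivative has size $\gtrsim|w|/H^2$. There are therefore $O(H\ell^2/|w|)$ choices of $\xi$, and
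\[
P_0\lesssim H^2+H\ell^3 .
\]
If $d\ge b+2$, then $P\lesssim P_0$. If $d=b+1$, the condition on $y_{d-1}$ holds only modulo $1$, and $O(\lambda_{d-1})$ integer differences are possible. Each of them accounts for $O(P_0)$ pairs, as one sees by sorting the points $(y_{d-1},y_d)$ into boxes and applying the Cauchy--Schwarz inequality. In both cases $P\lesssim H^{4-n_d}$.

Finally let $b=4$ and $d=7$. The conditions on $y_5$ and $y_6$ show that $u_5$ and $u_6$ differ by $O(H^{-t/4})=O(1/H)$ at the two points. Hence $|w|\lesssim1$ and $P\lesssim H^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lowprop}]
We apply Lemma \ref{rules} in four ranges. The side condition in part (i) is clear each time.

If $2\le t\le3$, take $b=2$ and $\delta_2=0$. Since $n_3\ge1$, the number $1/12$ is admissible.

If $7/2\le t\le4$, take $b=3$ and put $x=1-t/4$. By the first range we may take $\delta_3=\frac12\min(x,1/12)$. Then
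\[
20\delta_4=5-t+8\delta_3,\qquad30\delta_5=\frac t2+10\delta_4+8\delta_3=\frac52+12\delta_3 .
\]
Thus $\delta_5\ge\min(x,1/10)$, and this number is admissible.

If $9/2\le t\le5$, take $b=4$. For $t'\in[t-1,4t/5]$ we have $1-t/5\le\min(1-t'/4,1/10)$. So we may take $\delta_4=(5-t)/10$. Then
\begin{gather*}
30\delta_5=6-t+10\delta_4,\qquad42\delta_6=\min(2,3t/7)+12\delta_5+10\delta_4,\\
56\delta_7=2+14\delta_6+12\delta_5+10\delta_4 .
\end{gather*}
Here $12\delta_5+10\delta_4=(47-9t)/5$, and we find $\delta_7=\delta(t)$.

If $5\le t\le6$, take $b=5$ and $\delta_5=0$. Then $42\delta_6=7-t\ge1$.
\end{proof}

\section{Estimate of Exponential Sums: Large Frequencies}\label{high}

Let $f$ be as in Theorem \ref{lattice}. Subtracting an integer multiple of $x$ from $f(x)$, we may assume $f'=O(1)$. Define $x_s$ and $\phi$ by
\begin{equation}\label{phi}
f'(x_s)=-s,\qquad M\phi(s)=f(x_s)+sx_s .
\end{equation}
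Then $M\phi'(s)=x_s$, $|\phi''|\asymp1$ and $\phi^{(j)}=O(1)$ for $j\ge2$, on a neighborhood of fixed size of the interval $-f'(J_0)$.

Let $\kappa_0$ be the infimum of the exponents $\ge\kappa$ with which Theorem \ref{lattice} holds for all choices of $c_0$ and $C_j$. Thus $\kappa\le\kappa_0\le1$, and our goal is $\kappa_0=\kappa$. In this section $M^{1/4}\le H\le M^{2/5}$ and $T=MH$. The number of integers within $\delta$ of $y$ is at most $4\delta-\psi(y+2\delta)+\psi(y-2\delta)$. Covering $2J_0$ by four intervals of length $M/2$, we obtain
\begin{equation}\label{near}
\#\{(n,k)\in\Z^2:n\in2J_0,\ |k-f(n)|\le\delta\}\lessapprox\delta M+M^{\kappa_0}.
\end{equation}

Let $\sigma_1\le\sigma_2\le\sigma_3$ be powers of two with
\[
\sigma_1\asymp\max(T^{-1/2},H^{-2}),\quad\sigma_2\asymp\max(T^{-7/15},H^{-2}),\quad\sigma_3\asymp T^{-2/5},
\]
all at least $H^{-2}$. Fix a constant $K$. For a dyadic interval $I$ with center $s_I$, put
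\[
\mathcal M(I)=1+\sup_m\Bigl|\sum_{a,q}m(q/H,a/q)\,e(Mq\phi(a/q))\Bigr|,
\]
where $m\in\mathcal B_1(I)$ vanishes unless $1/K\le q/H\le K$. Let $\mathcal S_\nu(\sigma)=\sum\mathcal M(I)^\nu$, summed over the dyadic $I$ of length $\sigma$ within distance $K\sigma_3$ of $-f'(J_0)$. Our estimates hold for every fixed $K$, and when $\mathcal S_\nu$ appears on the right side of an inequality, $K$ may have been increased.

\begin{proposition}\label{highprop}
With $\Gamma=1+HM^{\kappa_0-1}$ we have
\[
M^{1/2}H^{-3/2}\mathcal S_1(\sigma_3)\lessapprox\bigl(M^{2/3}H^{-1/6}+M^{73/120}H^{1/40}\bigr)\Gamma^{7/24}.
\]
\end{proposition}

Let $\sigma$ be one of the $\sigma_j$, and put $n=H^2\sigma$. To an interval $I$ of length $\sigma$ we attach the lattice
\[
\Lambda_I=A_I\Z^2,\qquad A_I(q,a)=\Bigl(\frac qH,\frac{a-s_Iq}{H\sigma}\Bigr),
\]
of covolume $1/n$. The terms of $\mathcal M(I)$ correspond to points of $\Lambda_I$ in a bounded region. Call $I$ \emph{regular} if the shortest nonzero vector of $\Lambda_I$ has length at least $c'/n$, for a small constant $c'$. Then a bounded region contains $O(n)$ lattice points, so
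\begin{equation}\label{triv}
\mathcal M(I)\lesssim n\qquad(I\text{ regular}).
\end{equation}
If $I$ is not regular, all its terms lie on one line through the origin, by comparison of determinants. A line of slope $a_0/q_0$, in lowest terms, carries $O(H/q_0)$ terms and belongs to $O(1)$ intervals. Hence
\begin{equation}\label{irr}
\sum_{I\text{ not regular}}\mathcal M(I)^2\lesssim\sigma^{-1}+\sum_{q_0\lesssim H}q_0(H/q_0)^2\lessapprox H^2 .
\end{equation}

\begin{lemma}\label{fine}
We have $\mathcal S_2(\sigma_1)\lessapprox H^2\Gamma$.
\end{lemma}

\begin{proof}
Let $\sigma=\sigma_1$. If $T\ge H^4$, then $n\asymp1$, and \eqref{triv} and \eqref{irr} suffice. Otherwise $T\sigma^2\asymp1$. The part of the phase that is nonlinear in $(a,q)$ can then be absorbed into $m$, and Poisson summation gives
\[
\mathcal M(I)\lesssim1+n\sum_{(j,k)\in\Z^2}\bigl(1+H\sigma|j-x_I|+H|k-f(x_I)-f'(x_I)(j-x_I)|\bigr)^{-N},
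\]
where $x_I=x_{s_I}$. Consider the terms in which the bracket is $\asymp L$, for a power of two $L$. If $L\sigma$ is less than a small constant, then $j\in2J_0$ and $|k-f(j)|\lesssim L^2/H$ by Taylor's formula. The points $x_I$ are spaced by $\asymp M\sigma\asymp1/(H\sigma)$, so each $(j,k)$ occurs for $O(L)$ intervals, and we can use \eqref{near}. For larger $L$ there are $O(L^4)$ triples $(I,j,k)$, whose total contribution is $O(1)$. Altogether
\[
\mathcal S_1(\sigma)\lessapprox\sigma^{-1}+n(M/H+M^{\kappa_0}).
\]
By \eqref{triv} and \eqref{irr}, $\mathcal S_2(\sigma)\lessapprox H^2+n\mathcal S_1(\sigma)$. Since $n^2M/H\asymp H^2$, the lemma follows.
\end{proof}

\begin{lemma}\label{two}
With the sums on the left restricted to regular intervals,
\begin{align}
\sum_{|I|=\sigma_2}\mathcal M(I)^{3/2}&\lessapprox H\,\mathcal S_2(\sigma_1)^{1/2},\label{six}\\
\sum_{|I|=\sigma_3}\mathcal M(I)&\lessapprox\sigma_3^{-5/12}H^{1/3}\,\mathcal S_2(\sigma_1)^{1/6}\,\mathcal S_2(\sigma_2)^{1/4}.\label{twelve}
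\end{align}
\end{lemma}

\begin{proof}
Let $d\in\{2,3\}$, $\sigma=\sigma_d$ and $T_0=T\sigma^2$. Note that $T_0\gtrsim T^{1/15}$, $\sigma T_0\lesssim1$ and $\sigma T_0^2\lesssim1$.

STEP 1. \emph{Reduction to model (Q).} By choosing a reduced basis, one can write any unimodular lattice as $\mathbf g\,\mathrm{diag}(\lambda,1/\lambda)\Z^2$. Here $\lambda$ is a power of two comparable to the length of its shortest vector, and $\mathbf g$ lies in a fixed compact subset of $SL_2(\R)$. So the regular intervals fall into $O(\log H)$ classes, in each of which
\[
\Lambda_I=\mathbf g_I\Lambda .
\]
The lattice $\Lambda$ depends only on the class, and $\mathbf g_I=(g_{ij})\in SL_2(\R)$ lies in a small fixed neighborhood of the identity. Fix one class. The dual lattice $\Lambda^*$ is a rotation of $n\Lambda$, so its nonzero vectors have length $\gtrsim1$.

Write $(r_I,u_I)=A_I(q,a)=\mathbf g_I(r,u)$ and $v=u/r$. By Taylor's formula,
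\[
Mq\phi(a/q)=\text{(linear form)}+\tfrac12T_0\phi''(s_I)\frac{u_I^2}{r_I}+\text{(remainder)}.
\]
All derivatives of the remainder in $(r,v)$ are $O(T\sigma^3)=O(1)$. Since $u_I=(g_{21}r_I+u)/g_{11}$, the first two terms add up to $r\Phi_{y^I}(v)$ for a point $y^I$ with
\begin{equation}\label{yI}
y_2^I=\tfrac12T_0\phi''(s_I)g_{11}^{-3},\qquad y_3^I=g_{12}/g_{11}.
\end{equation}
We use model (Q) with $\ell_j=\sigma_j/\sigma$ for $j<d$. The conditions $T_0\ell_j^{j+1}\gtrsim1$ hold by the choice of the $\sigma_j$. For $\mathfrak a$ we take a smooth cut-off function equal to $1$ on $[1/(2K),2K]\times[-2,2]$.

The remainder can be absorbed into the multipliers, and $v\mapsto a/q$ is a M\"obius map with derivative $\asymp\sigma$. Hence $\mathcal M(I)\lesssim F_{[0,2)}(y^I)$. Conversely, if $\omega$ has level $j$, then $F_\omega(y^I)$ is bounded by a constant times the sum of $\mathcal M(I')$ over the $O(1)$ intervals $I'$ of length $\sigma_j$ near the image of $\omega$. Thus
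\[
\sum_IG_{j,[0,2)}(y^I)\lesssim\mathcal S_2(\sigma_j).
\]
Moreover $Z\lesssim n$ and $V\asymp nT_0^2$.

STEP 2. \emph{The pair count.} We show that
\begin{equation}\label{P}
P\lesssim\sigma^{-1}+(\sigma T_0)^{-2}\lesssim(\sigma T_0)^{-2}.
\end{equation}
Suppose that the cells of $y^I$ and $y^{I'}$ meet. Write $s=s_I$, $s'=s_{I'}$ and $\mathbf g_{I'}=(g'_{ij})$. By \eqref{yI}, the first row of $\mathbf g_{I'}\mathbf g_I^{-1}$ is $(g_{11}'/g_{11},0)+O(1/T_0)$, and
\[
(g_{11}'/g_{11})^3\phi''(s)=\phi''(s')+O(1/T_0).
\]
The matrix
\[
\gamma=\begin{pmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{pmatrix}=A_{I'}^{-1}\mathbf g_{I'}\mathbf g_I^{-1}A_I
\]
belongs to $SL_2(\Z)$, and the first row of $\mathbf g_{I'}\mathbf g_I^{-1}$ equals $(\gamma_1+\gamma_2s,\sigma\gamma_2)$. Put $\gamma s=(\gamma_3+\gamma_4s)/(\gamma_1+\gamma_2s)$. We obtain
\begin{gather}
|\gamma_2|\lesssim(\sigma T_0)^{-1},\qquad\tfrac12\le\gamma_1+\gamma_2s\le2,\qquad s'=\gamma s+O(\sigma),\notag\\
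(\gamma_1+\gamma_2s)^3\phi''(s)-\phi''(\gamma s)=O(1/T_0).\label{match}
\end{gather}
In particular, $\gamma$ and $I$ determine $I'$ up to $O(1)$ choices. Since $\gamma_4=\gamma_2\cdot\gamma s+(\gamma_1+\gamma_2s)^{-1}$, all entries of $\gamma$ are $O(1+|\gamma_2|)$. So the matrices with $|\gamma_2|\le C$ give $O(\sigma^{-1})$ pairs.

Let $|\gamma_2|>C$, with $C$ large. For each $\gamma_2$ there are $O(|\gamma_2|)$ matrices, because $\gamma_1\gamma_4\equiv1\pmod{\gamma_2}$. For each matrix, the $s$ with $\frac12\le\gamma_1+\gamma_2s\le2$ for which $s$ and $\gamma s$ lie in the range of slopes form an interval. On it the left side of \eqref{match} has derivative of size $\asymp|\gamma_2|$. This leaves $O((|\gamma_2|\sigma T_0)^{-1})$ intervals $I$. Summing over the matrices gives \eqref{P}.

STEP 3. We now have $VZP\lesssim n^2\sigma^{-2}=H^4$. Proposition \ref{sieve} with $d=2$, $\nu=3/2$ gives \eqref{six}. With $d=3$, $\nu=1$ it gives \eqref{twelve}.
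\end{proof}

\begin{proof}[Proof of Proposition \ref{highprop}]
By \eqref{triv}, \eqref{irr}, \eqref{six} and Lemma \ref{fine},
\[
\mathcal S_2(\sigma_2)\lessapprox H^2(H^2\sigma_2)^{1/2}\Gamma^{1/2}.
\]
We insert this and Lemma \ref{fine} into \eqref{twelve}. By \eqref{irr}, the intervals that are not regular contribute $\lessapprox H\sigma_3^{-1/2}\lesssim T^{1/6}H^{7/6}$, since $T\le H^5$. Therefore
\[
\mathcal S_1(\sigma_3)\lessapprox T^{1/6}H^{7/6}\bigl(1+H^2T^{-7/15}\bigr)^{1/8}\Gamma^{7/24},
\]
which is the assertion.
\end{proof}

\section{The Associated Lattice Point Problem}\label{lat}

\begin{proof}[Proof of Theorem \ref{lattice}]
We keep the notation $\phi$ and $\kappa_0$ of Section \ref{high}, and assume that $M$ is large and $\varepsilon$ is small. Let $\delta=M^{\kappa-1}$. Let $\psi_\delta$ be the convolution of $\psi$ with $\delta^{-1}\zeta(\cdot/\delta)$, where $\zeta\ge0$ is smooth, even, supported in $[-1,1]$, and has integral $1$. Since $\psi(y)-y$ is nonincreasing,
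\[
\psi_\delta(y+\delta)-2\delta\le\psi(y)\le\psi_\delta(y-\delta)+2\delta .
\]
So, after adding a constant to $f$, it suffices to bound $\sum_{n\in J}\psi_\delta(f(n))$. We expand $\psi_\delta$ in its Fourier series and use a smooth dyadic partition of the frequencies. The sum splits into pieces
\[
E(H)=\frac1H\sum_qw(q/H)\sum_{n\in J}e(qf(n))
\]
and their conjugates, where $w$ is supported in $[1/2,2]$ and has bounded derivatives. The pieces with $H>M^{1-\kappa+\varepsilon}$ contribute $O(1)$.

Van der Corput's transformation \cite[Lemma 3.6]{GK} states that
\[
\sum_{n\in J}e(qf(n))=\sum_{a/q\in-f'(J)}\frac{e(Mq\phi(a/q)\pm1/8)}{|qf''(x_{a/q})|^{1/2}}+O\bigl(\log(q+2)+(M/q)^{1/2}\bigr).
\]
Hence $E(H)=M^{1/2}H^{-3/2}S+O(M^{1/2})$, where
\[
S=\sum_{a/q\in-f'(J)}m(q/H,a/q)\,e(Mq\phi(a/q))
\]
and $m$ has bounded derivatives. The trivial bound $S=O(H^2)$ gives $E(H)=O(M^\kappa)$ for $H\le M^{1/5}$. For larger $H$ we define $t\le6$ by $MH=H^t$, and we put $t_0=3374/743=4.541\ldots$. Note that
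\begin{equation}\label{t0}
\delta(t_0)=\frac{5-t_0}6,\qquad\kappa=\frac23-\frac1{6(t_0-1)}.
\end{equation}

CASE 1. $t\ge t_0$. Fix a large integer $Q$. Split $S$ into $O(1)$ parts in which $q\equiv q_0\pmod Q$ and $a/q-s_1\in[1/Q,2/Q)$, for some $0\le q_0<Q$ and $s_1\in Q^{-1}\Z$. Write $q=Qq'+q_0$ and $a=a'+Qs_1q'$ with $a',q'\in\Z$. Put $x=Q(a-s_1q)/H\in[1/2,4]$ and $z=q/H\in[1/2,2]$. Then
\[
Mq\phi(a/q)=\text{(linear form)}+\frac{MH\phi''(s_1)}{2Q^2}\Bigl(\frac{x^2}z+O(1/Q)\Bigr),
\]
where the error term may be differentiated any fixed number of times. Also $(x,z)$ differs from $(a',q')Q/H$ by a constant of size $O(1/H)$. So the phase has the form \eqref{mono} in the variables $(a',q')$, with $H/Q$ in place of $H$. For fixed $a'$, the variable $q'$ runs over an interval, and $m$ can be removed by partial summation.

Thus $E(H)\lessapprox M^{1/2}H^{1/2-\delta^*}+M^{1/2}$ for any admissible $\delta^*$. This is $O(M^\kappa)$ if
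\[
\delta^*\ge\tfrac12-(\kappa-\tfrac12)(t-1).
\]
By \eqref{t0}, $\delta^*=\delta(t)$ gives equality at $t=t_0$. The right side has slope less than $-0.119$, while $\delta(t)$ has slope at least $-3/70$. So the inequality holds on $[t_0,5]$. For $t\ge5$ the right side is less than $0.022<1/42$. By Proposition \ref{lowprop}, $E(H)\lessapprox M^\kappa$ in Case 1.

CASE 2. $t<t_0$. Then $M^{1/4}\le H\le M^{2/5}$. Apply a smooth partition of unity at scale $\sigma_3$ to $a/q$. The pieces that meet an endpoint of $-f'(J)$ have $O(H^2\sigma_3+H)$ terms, and contribute $O(M^{1/2})$ to $E(H)$. The other pieces contribute $O(\mathcal S_1(\sigma_3))$ to $S$. By \eqref{t0} we have $M^{2/3}H^{-1/6}\le M^\kappa$. Also $73/120+1/100<\kappa$ and $\Gamma\lesssim M^{\kappa_0-\kappa+\varepsilon}$. So Proposition \ref{highprop} gives
\[
E(H)\lessapprox M^{\kappa+\frac7{24}(\kappa_0-\kappa)+\varepsilon}.
\]

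The two cases hold for all choices of $c_0$ and $C_j$. Hence $\kappa_0\le\kappa+\frac7{24}(\kappa_0-\kappa)$, which forces $\kappa_0=\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}]
By the classical octant decomposition (see \cite{Kr}), the remainder equals
\[
-8\sum_{0<n\le\sqrt{X/2}}\psi\bigl(\sqrt{X-n^2}\bigr)+O(1).
\]
Apply Theorem \ref{lattice} on $O(1)$ intervals of length $\sqrt X/10$, and note that $\kappa/2<0.3098$.
\end{proof}

We turn to the curve \eqref{g}, whose curvature is unbounded near $t=1$. As in \cite{GMWW}, we exchange the coordinates there. Put $G(x)=\mu g(x/\mu)$.

\begin{proposition}\label{cusp}
Uniformly in $\beta\in\R$ and in intervals $J\subset[0,\mu-\mu^{1/3}]$,
\[
\sum_{n\in J}\psi(G(n)+\beta)=O_\varepsilon(\mu^{\kappa+\varepsilon}).
\]
\end{proposition}

\begin{proof}
Since $g''(t)=1/(\pi\sqrt{1-t^2})$, Theorem \ref{lattice} covers the range $n\le(1-c)\mu$, for any fixed $c>0$. We cut the rest into $O(\log\mu)$ intervals on which $\mu-n\asymp\mu K^{-2}$, with $K$ large and $K\lesssim\mu^{1/3}$.

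On such an interval $|G'|\asymp1/K$ and $G\asymp\mu K^{-3}$. By Lemma \ref{inv}, up to an error $O(K)$ the sum equals $\sum_k\psi(f(k))$, where
\[
f(k)=\mu g^{-1}((k-\beta)/\mu),\qquad k-\beta\asymp\mu K^{-3}.
\]
If $K\ge\mu^{1/4}$, this sum has $O(\mu^{1/4})$ terms. Otherwise put $M=\mu K^{-4}$. The function $g(1-w)^{2/3}$ is analytic at $w=0$, with nonzero derivative. So $1-g^{-1}(y)$ is an analytic function of $y^{2/3}$ with a simple zero at the origin. It follows that
\[
|f''|\asymp M^{-1},\qquad|f^{(j)}|\lesssim\mu^{1-j}K^{3j-2}\le M^{1-j}\quad(j\ge2).
\]
We apply Theorem \ref{lattice} on $O(K)$ intervals of length $M$. The result is $O(KM^{\kappa+\varepsilon})=O(\mu^{\kappa+\varepsilon})$, because $4\kappa>1$.
\end{proof}

\section{From Lattice Points to Eigenvalues}\label{spec}

For an integer $n\ge0$, let $N_n(\mu)$ count the positive zeros up to $\mu$ of the Bessel function $J_n$ in the Dirichlet case, and of $J_n'$ in the Neumann case. For $J_0'$ the zero at the origin is also counted. By separation of variables, the number of eigenvalues not exceeding $\mu^2$ is $\sum_{|n|<\mu}N_{|n|}(\mu)$. It suffices to treat this count, since the strict count is its limit from the left.

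Put $\beta=1/4$ in the Dirichlet case and $\beta=3/4$ in the Neumann case. The following lemma is contained in the enclosures of Filonov, Levitin, Polterovich and Sher \cite[Corollaries 1.7 and 1.13]{FLPS}. The Neumann upper bound there takes this form once $8(\mu^2-n^2)^3\ge3\mu^4+4n^2\mu^2$, which is true in the stated range.

\begin{lemma}[\cite{FLPS}]\label{bessel}
If $0\le n\le\mu-\mu^{1/3}$ and $\delta_n=\mu^{1/2}(\mu-n)^{-3/2}$, then
\[
\lfloor G(n)+\beta-\delta_n\rfloor\le N_n(\mu)\le\lfloor G(n)+\beta+\delta_n\rfloor .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
For $\mu-\mu^{1/3}<n<\mu$ we have $G(n)=O(1)$. Also $N_n(\mu)\le N_n(\mu+2\mu^{1/3})=O(1)$, by Lemma \ref{bessel}.

Split the remaining $n\ge0$ into $O(\log\mu)$ blocks on which $\mu-n\asymp\Delta\ge\mu^{1/3}$. On each block replace $\delta_n$ by its maximum $\delta$, and use
\[
\lfloor G(n)+\beta\pm\delta\rfloor=G(n)+\beta-\tfrac12\pm\delta-\psi(G(n)+\beta\pm\delta).
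\]
Since $\delta\Delta\lesssim\mu^{1/3}$, Proposition \ref{cusp} gives
\[
\sum_{|n|<\mu}N_{|n|}(\mu)=\sum_{|n|<\mu}\bigl(G(|n|)+\beta-\tfrac12\bigr)+O(\mu^{\kappa+\varepsilon}).
\]
The derivative of $G(|x|)$ has bounded total variation, and $\int_0^1g=1/8$. By Euler's summation formula, the sum on the right is
\[
\frac{\mu^2}4+(2\beta-1)\mu+O(1)=\frac{\mu^2}4\mp\frac\mu2+O(1).
\]
These are the two Weyl terms of the unit disk.
\end{proof}

\appendix
\section{A Lemma on Inverse Functions}

The following identity is standard.

\begin{lemma}\label{inv}
Let $f\in C^2[a,b]$, and suppose that $f'$ is monotone with $1/K\le-f'\le K$, where $K\ge1$. Then
\[
\sum_{a<n\le b}\psi(f(n))=\sum_{f(b)<k\le f(a)}\psi(f^{-1}(k))+O(K).
\]
\end{lemma}

\begin{proof}
Count the lattice points with $a<n\le b$ and $f(b)<k\le f(n)$ by columns. Their number is $\sum_n(\lfloor f(n)\rfloor-\lfloor f(b)\rfloor)$. Since $f'$ is monotone, $\int_a^b\psi f'=O(K)$. So by Euler's summation formula the number equals
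\[
\int_a^b(f-f(b))+\psi(a)(f(a)-f(b))+\psi(f(b))(b-a)-\sum_n\psi(f(n))+O(K).
\]
Counting by rows gives the same first three terms, with $\sum_k\psi(f^{-1}(k))$ in place of the last sum.
\end{proof}

\end{document}
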